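\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{ThmAlpha}{Theorem}
\renewcommand{\theThmAlpha}{\Alph{ThmAlpha}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\newcommand{\cidem}{\operatorname{cIdem}}
\newcommand{\Idem}{\operatorname{Idem}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\ind}{\operatorname{ind}}
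\DeclareMathOperator*{\colim}{colim}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fU}{\mathfrak U}

\begin{document}
\title{Hochster's Theorem for Smashing Frames}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which frames with a countable basis are smashing frames of compactly-rigidly generated tensor-triangular categories. They are exactly the topologies of the locally compact sober spaces in which every ultrafilter has a nonempty connected set of limits. In particular, a smashing frame with a countable basis is always spatial. We prove that a smashing frame of finite dimension is spatial as well.

With no countability hypothesis, we realize every stably compact space, hence every compact Hausdorff space and every spectral space, as a smashing spectrum. In all our realizations the Balmer spectrum is as small as the frame permits. For example, there is a category whose Balmer spectrum is a point and whose smashing ideals are the open subsets of $[0,1]$. The construction glues algebras in Deligne's categories, which behave like intervals that no smashing localization can cut.
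\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Hochster proved that the Zariski spectra of commutative rings are exactly the spectral spaces \cite{Hoc69}. Together with Thomason's classification of thick ideals \cite{Tho97}, this settles which frames are Balmer frames: exactly the coherent ones; see \cite{KP17}.

A compactly-rigidly generated category $\cC$ has a finer invariant, its frame $\cidem(\cC)$ of smashing ideals \cite{BKS20}. The Balmer frame is a subframe
\[
\cidem_f(\cC)\subset\cidem(\cC),
\]
and the telescope conjecture for $\cC$ asserts equality. It fails for some commutative rings \cite{Kel94} and for spectra \cite{BHLS23}. To do geometry with the larger frame, one needs to know what it can look like.

\begin{qu}\label{qu:main}
Which frames are smashing frames of compactly-rigidly generated categories? When is such a frame the topology of a space?
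\end{qu}

Without compact generation there is no constraint, since Aoki's computation for sheaves realizes every frame \cite{Aok24}. With compact generation, Balchin and Stevenson asked whether the smashing frame is always spatial \cite{BS21}. A sufficient condition in terms of purity was given in \cite{GMS26}, and Barthel and Heard then found a counterexample \cite{BH26}. Liang and Zou proved that smashing frames are $\omega_1$-coherent \cite{LZ26}. Liang \cite{Lia26} developed their recollement theory and reduced the spatiality problem for spectra to the monochromatic layers. He also proved that $\cidem_f(\cC)$ contains the subframe $\mathrm Z(\cidem(\cC))$ generated by the complemented elements.

We answer Question~\ref{qu:main} completely for frames with a countable basis. For these frames $\omega_1$-coherence is automatic, so the answer rests on new constraints.

\subsection{Main results}

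\subsubsection*{The classification}

\begin{de}
A space has \textbf{connected limits} if, for every ultrafilter on it, the set of limit points is nonempty and connected.
\end{de}

Such a space is compact, and every compact Hausdorff space is an example. Given a closed relation $R\subset S\times S$ on a profinite set, write
\[
\cO(S,R)=\{U\subset S\text{ open}\mid s\in U\text{ and }(s,s')\in R\text{ imply }s'\in U\}.
\]
The relation is not required to be transitive.

\begin{ThmAlpha}[\ref{thm:main}]\label{thmA}
Let $F$ be a frame with a countable basis. The following are equivalent:
\begin{enumerate}
\item $F\simeq\cidem(\cC)$ for a compactly-rigidly generated $\cC$.
\item $F\simeq\cO(X)$ for a locally compact sober space $X$ with connected limits.
\item $F\simeq\cO(S,R)$ for a closed relation $R$ on a profinite set $S$.
\end{enumerate}
\end{ThmAlpha}

Some consequences are listed below; see Corollary~\ref{cor:stably} and Example~\ref{ex:list}. Here $Y^+$ is obtained from $Y$ by adding a point whose only neighbourhood is $Y^+$.

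\begin{center}
\begin{tabular}{ll}
\toprule
\textbf{Space $X$} & \textbf{Is $\cO(X)$ a smashing frame?}\\
\midrule
any compact Hausdorff space & yes\\
any spectral space & yes\\
$Y^+$, for $Y$ second countable and sober & if and only if $Y$ is locally compact\\
$\mathbb Q^+$ and $(\mathbb N^{\mathbb N})^+$ & no\\
$[-1,1]$ with a doubled origin & no\\
\bottomrule
\end{tabular}
\end{center}

\subsubsection*{Spatiality}

One half of Theorem~\ref{thmA} gives a positive answer to the question of Balchin and Stevenson under a hypothesis on the frame alone. We prove it for intervals, together with a second criterion.

\begin{ThmAlpha}[\ref{thm:continuous}, \ref{thm:dimension}]\label{thmB}
Let $\cC$ be compactly-rigidly generated and let $G$ be an interval in $\cidem(\cC)$.
\begin{enumerate}
\item If $G$ has a countable basis, then $G$ is continuous, and hence spatial.
\item If $G$ has finite inductive dimension, then $G$ is spatial.
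\end{enumerate}
\end{ThmAlpha}

We do not decide whether the smashing frame of spectra is spatial. Theorem~\ref{thmB} shows that it can fail to be spatial only if some $\Idem(\Sp_{T(n)})$ has neither a countable basis nor finite dimension (Corollary~\ref{cor:spectra}).

\subsubsection*{Realization and the telescope inclusion}

The construction needs no countability. It also attains Liang's lower bound for the Balmer frame.

\begin{ThmAlpha}[\ref{thm:relation}, \ref{cor:stably}]\label{thmC}
For every closed relation $R$ on a profinite set $S$, there is a compactly-rigidly generated $\cC$ with
\[
\cidem(\cC)\simeq\cO(S,R)
\qquad\text{and}\qquad
\cidem_f(\cC)=\mathrm Z(\cidem(\cC)).
\]
In particular, the topology of every stably compact space $X$ is a smashing frame. If $X$ is nonempty and connected, the Balmer spectrum of $\cC$ is a point.
\end{ThmAlpha}

Thus every continuum is the smashing spectrum of a category with a one-point Balmer spectrum. Stably compact spaces also appear in Aoki's continuous spectrum \cite{Aok25}, which records a particular class of idempotents of a dualizable category. Theorem~\ref{thmC} concerns all idempotents of a compactly generated one.

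The main ingredient is an affine space of non-integral dimension, namely the symmetric algebra on the generator of Deligne's category $\mathrm{Rep}(GL_t)$. Barthel, Hyslop and Ramzi used the free rigid category on a pointed object, of which this is a version, to disprove the nerves of steel conjecture \cite{BHR26}. The idea of using it comes from their paper. We prove that this affine space, and any product of copies of it, has no nontrivial smashing ideal (Theorem~\ref{thm:field}). Yet its tautological vector vanishes at one point and is split at another. We can therefore attach one such space along each edge of $R$. This identifies the two ends of the edge in the smashing frame, while leaving enough maps between compact objects to produce every invariant open set.

\subsection{Outline}

Section~\ref{sec:prelim} recalls the background. Section~\ref{sec:constraints} proves Theorem~\ref{thmB} and the necessity of connected limits. Section~\ref{sec:field} constructs the smashing fields, and Section~\ref{sec:graphs} glues them to prove Theorem~\ref{thmC}. Section~\ref{sec:topology} is purely topological. It presents the spaces in Theorem~\ref{thmA} by closed relations and completes the proof.

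\subsection{Conventions and notations}

\begin{itemize}
\item A \textbf{compactly-rigidly generated} category is a compactly generated, presentably symmetric monoidal stable $\infty$-category whose compact and dualizable objects coincide. Unqualified, a \textbf{smashing frame} is the frame of smashing ideals of such a category.
\item We use the notation $\cidem$, $\cidem_f$ and $\Idem$ of \cite{Lia26}. As there, a \textbf{smashing field} is a category with exactly two smashing ideals.
\item Compact spaces need not be Hausdorff. A space is locally compact if each point has a basis of compact neighbourhoods. We write $x\le y$ if every open set containing $x$ contains $y$.
\item A \textbf{basis} of a frame is a subset of which every element is a join.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We collect the standard facts used later.

\subsection{Frames and spaces}

For $b\le a$ in a frame $F$, the interval $[b,a]$ is a frame, and $u\mapsto(u\vee b)\wedge a$ is a surjective frame map onto it. We write $b\ll a$ if every directed family with join at least $a$ has a member above $b$. The frame is \textbf{continuous} if each $a$ is the join of the elements $b\ll a$.

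The continuous frames are exactly the topologies of locally compact sober spaces \cite[V-5]{GHK03}. For open sets, $O\ll W$ holds if and only if every ultrafilter containing $O$ has a limit in $W$.

A \textbf{stably compact} space is a compact, locally compact sober space in which the intersection of two compact saturated sets is compact. Its patch topology is compact Hausdorff, its order $\le$ is patch-closed, and its open sets are the patch-open upper sets \cite[VI-6]{GHK03}.

\subsection{Smashing frames}

Let $\cC$ be compactly-rigidly generated. A map $K\to\one$ is coidempotent if and only if $K\otimes\cofib(K\to\one)=0$. For $a\in\cidem(\cC)$ we write
\[
K_a\longrightarrow\one\longrightarrow A_a
\]
for the associated cofiber sequence. Here $A_a$ is an idempotent commutative algebra.

\begin{prop}[{\cite{BF11,BKS20}, \cite[\S\S3--5]{Lia26}}]\label{prop:standard}
Let $a,b\in\cidem(\cC)$.
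\begin{enumerate}
\item We have $a\le b$ if and only if $K_a\otimes A_b=0$. In particular, a conservative symmetric monoidal left adjoint is injective on smashing ideals.
\item We have $K_{a\wedge b}\simeq K_a\otimes K_b$ and $A_{a\wedge b}\simeq A_a\times_{A_{a\vee b}}A_b$. Both $K_{(-)}$ and $A_{(-)}$ send directed joins to colimits.
\item The category $\Mod_{A_a}(\cC)$ is compactly-rigidly generated, with smashing frame $[a,1]$. The complemented elements of $[a,1]$ correspond to the idempotents of the ring $\pi_0\Map(\one,A_a)$.
\item The frame $\cidem_f(\cC)$ consists of the joins of the ideals $\langle M\rangle$ generated by compact objects $M$. It contains $\mathrm Z(\cidem(\cC))$.
\end{enumerate}
\end{prop}

\section{Constraints on Smashing Frames}\label{sec:constraints}

Throughout this section $\cC$ is compactly-rigidly generated. We derive properties of $\cidem(\cC)$ from the maps of compact objects into the unit.

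\subsection{Test maps}

The next lemma is a form of Krause's description of smashing ideals by idempotent ideals of morphisms \cite{Kra05}; see also \cite{BKS20}.

\begin{de}
A \textbf{test map} is a map $x\colon D\to\one$ with $D$ compact. It \textbf{lies in} $a\in\cidem(\cC)$, written $x\in a$, if it factors through $K_a\to\one$. A morphism $x\to x'$ of test maps in $\cC_{/\one}$ is \textbf{absorbing} if the induced map
\[
D\otimes\cofib(x)\longrightarrow D'\otimes\cofib(x')
\]
is null.
\end{de}

\begin{lem}\label{lem:test}
Let $a,b\in\cidem(\cC)$.
\begin{enumerate}
\item A test map lying in a directed join lies in one of its members.
\item We have $a\le b$ if and only if every test map in $a$ lies in $b$.
\item Every test map in $a$ factors through $y\otimes y$ for some test map $y\in a$. If also $y\in b$, then $y\otimes y\in a\wedge b$.
\item Every $x\in a$ admits an absorbing morphism $x\to x'$ with $x'\in a$.
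\item The colimit of a sequence $x_0\to x_1\to\cdots$ of absorbing morphisms is coidempotent. A test map lies in the resulting smashing ideal if and only if it factors through some $x_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from compactness. Write $K_a$ as the filtered colimit of the compact objects $D'$ over it. Then $K_a\simeq K_a\otimes K_a$ is the colimit of the objects $D'\otimes D'$, which gives (3).

For (4), choose a lift $D\to K_a$ of $x$. The colimit of $D'\otimes\cofib(D'\to\one)$ over the factorizations $D\to D'\to K_a$ is $K_a\otimes A_a=0$. Since $D\otimes\cofib(x)$ is compact, its map to one of the terms is null.

For (5), let $K=\colim_iD_i$. Then $K\otimes\cofib(K\to\one)$ is the colimit of the objects $D_i\otimes\cofib(x_i)$ along null maps, so it vanishes. The last assertion follows from compactness.

For (2), suppose that every test map in $a$ lies in $b$. Then each map $D'\otimes A_b\to A_b$ is null. Hence the equivalence
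\[
K_a\otimes K_a\otimes A_b\longrightarrow K_a\otimes A_b
\]
is null on each $D'\otimes K_a\otimes A_b$. Every map from a compact object to its source factors through one of these objects, and is therefore null. Thus $K_a\otimes A_b=0$. The converse is clear.
\end{proof}

\subsection{Countable bases}

We now diagonalize against a countable basis. The argument is analogous to the proof that a first countable hemicompact space is locally compact \cite{Are46}.

\begin{thm}\label{thm:continuous}
An interval of $\cidem(\cC)$ with a countable basis is a continuous frame.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:standard}(3), we may assume that the interval is $[0,w]$. Let $b_0,b_1,\dots$ be a basis closed under finite joins. Fix $a\le w$ and a test map $x_0\in a$. By Lemma~\ref{lem:test}(2), it suffices to find $i$ with $x_0\in b_i$ and $b_i\ll a$.

We construct elements $a=a_0\ge a_1\ge\cdots$ and absorbing morphisms $x_0\to x_1\to\cdots$ with $x_i\in a_i$. Given $x_i\in a_i$, choose an absorbing morphism $x_i\to x_{i+1}$ with $x_{i+1}\in a_i$. Then choose $y_i\in a_i$ such that $x_{i+1}$ factors through $y_i\otimes y_i$. There are two cases.
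\begin{itemize}
\item[(I)] Some $c\le w$ satisfies $y_i\in c$ and $b_i\not\le a_i\wedge c$. Put $a_{i+1}=a_i\wedge c$.
\item[(II)] There is no such $c$. Put $a_{i+1}=a_i$.
\end{itemize}
In both cases $x_{i+1}\in a_{i+1}$, by Lemma~\ref{lem:test}(3). In case (II) we have $b_i\ll a$. Indeed, a directed family with join at least $a$ has a member $c$ with $y_i\in c$, and then $b_i\le c$.

Let $e$ be the smashing ideal given by $\colim_ix_i$. Each $x_j$ lies in each $a_i$, so $e\le a_i$ for all $i$ by Lemma~\ref{lem:test}(2) and (5). Now $e$ is the directed join of the basis elements below it, and $x_0\in e$. Hence $x_0\in b_i\le e$ for some $i$. Since $b_i\le a_{i+1}$, step $i$ was not in case (I). Therefore $b_i\ll a$.
\end{proof}

\subsection{Limits of ultrafilters}

The second constraint reflects the compactness of the unit.

\begin{prop}\label{prop:limits}
If $\cidem(\cC)\simeq\cO(X)$, then $X$ has connected limits.
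\end{prop}

\begin{proof}
Let $\fU$ be an ultrafilter on $X$. Its set of limits $\Lambda$ is the filtered intersection of the closed sets $Z\in\fU$. For closed $Z$, write $A_Z=A_{X\setminus Z}$. Since the unit is compact,
\[
\pi_0\Map(\one,A_\Lambda)=\colim_{Z\in\fU}\pi_0\Map(\one,A_Z).
\]
The rings on the right are nonzero, so $\Lambda\neq\emptyset$.

Suppose that $\Lambda=\Lambda_1\sqcup\Lambda_2$ with both parts closed. The corresponding idempotent lifts to an idempotent for some closed $Z\in\fU$. Thus $Z=Z_1\sqcup Z_2$ with $Z_i$ closed and $Z_i\cap\Lambda=\Lambda_i$. One of the $Z_i$ belongs to $\fU$, and so contains $\Lambda$. The other part of $\Lambda$ is then empty.
\end{proof}

\subsection{Finite dimension}

This subsection is not needed for Theorem~\ref{thmA}. We use the pointfree form of the small inductive dimension.

\begin{de}
The \textbf{boundary} of an element $u$ of a frame $F$ is the frame $\partial u=[u\vee\neg u,1]$, where $\neg u$ is the pseudocomplement. We write $\ind F\le-1$ if $F$ has one element. For $n\ge0$, we write $\ind F\le n$ if the elements $u$ with $\ind\partial u\le n-1$ form a basis.
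\end{de}

\begin{lem}\label{lem:hereditary}
If $\ind F\le n$, then $\ind[b,a]\le n$ for every interval of $F$.
\end{lem}

\begin{proof}
We use induction on $n$; the case $n=-1$ is clear. The quotient map $\rho\colon F\to[b,a]$ sends a basis to a basis. Let $u\in F$ and $z=u\vee\neg u$. The boundary of $\rho(u)$ is an interval $[b',a]$ with $b'\ge\rho(z)\ge z\wedge a$. By distributivity, $c\mapsto c\vee z$ identifies it with $[b'\vee z,a\vee z]$. This is an interval of $\partial u$, so the inductive hypothesis applies.
\end{proof}

\begin{thm}\label{thm:dimension}
An interval of $\cidem(\cC)$ of finite inductive dimension is spatial.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:hereditary}, it suffices to show that $[b,a]$ has a point whenever $b<a$ and $\ind[b,a]\le n$. We use induction on $n$; the case $n=-1$ is vacuous.

Choose a nonzero map $h\colon D\to K_a\otimes A_b$ with $D$ compact. By compactness and Zorn's lemma, there is a maximal $c\in[b,a]$ such that $h$ remains nonzero in $K_a\otimes A_c$. Then $c<a$. If $c$ is a prime element of $[c,a]$, we have a point.

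Otherwise there are $v_0,v_1\in[c,a]$, both different from $c$, with $v_0\wedge v_1=c$. Choose $v$ with $c<v\le v_0$ whose boundary in $[c,a]$ has dimension at most $n-1$. Its pseudocomplement $v'$ in $[c,a]$ satisfies $v'\ge v_1>c$. If $v\vee v'=a$, then Proposition~\ref{prop:standard}(2) gives
\[
K_a\otimes A_c\simeq(K_a\otimes A_v)\oplus(K_a\otimes A_{v'}).
\]
By maximality $h$ vanishes in both summands, a contradiction. Hence the boundary $[v\vee v',a]$ is nontrivial. It has a point by induction, and it is a quotient frame of $[b,a]$.
\end{proof}

\begin{cor}\label{cor:spectra}
If $\Idem(\Sp)$ is not spatial, then for some prime and some height $n$ the frame $\Idem(\Sp_{T(n)})$ has no countable basis and has infinite inductive dimension.
\end{cor}

\begin{proof}
By \cite[\S6.2]{Lia26}, each $\Idem(\Sp_{T(n)})$ is an interval of $\Idem(\Sp)$, and $\Idem(\Sp)$ is spatial if all these intervals are. Apply Theorems~\ref{thm:continuous} and~\ref{thm:dimension}.
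\end{proof}

\section{Smashing Fields from Deligne's Categories}\label{sec:field}

In this section we construct the categories that will be placed on the vertices and edges of a graph.

\subsection{Three algebras}

Fix an algebraically closed field $k$ of characteristic zero, an element $t\in k\setminus\mathbb Z$, and a set $I$. Let $\cA$ be the free idempotent complete $k$-linear symmetric monoidal category on dualizable objects $X_b$ of dimension $t$, for $b\in I$.

For one object this is Deligne's category $\mathrm{Rep}(GL_t)$, which is semisimple abelian with $\operatorname{End}(\one)=k$ \cite[\S10]{Del07}. In general $\cA$ is a filtered union of external tensor products of copies of it, so it has the same properties. The same holds if the $X_b$ have different non-integral dimensions.

Let $\cV=\operatorname{Ind}(\cA)$, and let $\cK$ be its derived $\infty$-category. The tensor product of $\cV$ is exact, and $\cK$ is compactly-rigidly generated by the objects of $\cA$. For a commutative algebra $E$ in $\cK$, the category $\Mod_E=\Mod_E(\cK)$ is again compactly-rigidly generated. We call $E$ \textbf{discrete} if it lies in $\cV$. In that case $\Mod_E$ has a right complete $t$-structure, compatible with filtered colimits, whose heart consists of the $E$-modules in $\cV$.

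Write $Y_b=X_b^\vee$, and let $\omega_b\colon\one\to X_b\otimes Y_b$ be the coevaluation. Define discrete algebras
\[
E_b^0=\one,\qquad E_b^*=\Sym(Y_b),\qquad E_b^1=\Sym(X_b\oplus Y_b)/(\omega_b-1).
\]
There are evident algebra maps $E_b^*\to E_b^0$ and $E_b^*\to E_b^1$. The coevaluation defines the \textbf{tautological vector}
\[
f_b\colon E_b^i\longrightarrow X_b\otimes E_b^i
\]
for $i=*$, and by base change for $i=0,1$. It is zero for $i=0$. For $i=1$ it is a split monomorphism, split by multiplication with the generators $X_b$.

\begin{de}
A \textbf{type} is a function $c\colon I\to\{0,1,*\}$. We put $E_c=\bigotimes_{b\in I}E_b^{c(b)}$.
\end{de}

\begin{thm}\label{thm:field}
For every type $c$, the category $\Mod_{E_c}$ is a smashing field.
\end{thm}

\subsection{The generic point}

Fix $c$ and put $J=c^{-1}(*)$. Write $E=E_c$ and $\bar E=E_{\bar c}$, where $\bar c$ is obtained from $c$ by replacing every $*$ with $1$. We think of $E\to\bar E$ as the generic point.

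\begin{lem}\label{lem:generic}
The algebra $\bar E$ is nonzero, and a tensor product of two nonzero $\bar E$-modules is nonzero.
\end{lem}

\begin{proof}
We identify the heart by its universal property. A $k$-linear symmetric monoidal left adjoint from the heart to a presentably symmetric monoidal $k$-linear $1$-category amounts to the following data: dualizable objects $X_b$ of dimension $t$ and, whenever $\bar c(b)=1$, maps $\one\to X_b\to\one$ with composite the identity. Such maps amount to a decomposition $X_b=\one\oplus X_b'$ with $X_b'$ of dimension $t-1$. The heart is therefore $\operatorname{Ind}(\cA')$, where $\cA'$ is free on objects of dimensions $t$ and $t-1$. In particular it is nonzero and semisimple.

Each simple object of the heart is thus a retract of a free module $\bar E\otimes W$ with $W\in\cA$. Since $\pi_i\Map(W,M)=\Hom(W,\pi_iM)$, every $\bar E$-module $M$ is a sum of shifts of simple objects. The tensor product of two simple objects is discrete and is computed in $\cA'$. It is nonzero because $\one$ is a summand of $L\otimes L^\vee$ for every simple $L$.
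\end{proof}

We need a description of $\bar E$ as an $E$-module. The algebra $E_b^1$ is the colimit of the modules $\Sym^m(X_b)\otimes E_b^*$ along multiplication by $\omega_b$. For a pair $\lambda=(J_0,m)$, with $J_0\subset J$ finite and $m\ge0$, put
\[
T_\lambda=\bigotimes_{b\in J_0}\Sym^m(X_b),\qquad
\omega_\lambda=\prod_{b\in J_0}\omega_b^m\colon\one\longrightarrow T_\lambda\otimes E.
\]
Then
\begin{equation}\label{eq:colim}
\bar E\simeq\colim_\lambda T_\lambda\otimes E
\end{equation}
is a filtered colimit of free modules, whose unit is given by the maps $\omega_\lambda$. In particular $\bar E$ is flat over $E$. Note that $\omega_\lambda$ is the coevaluation of $T_\lambda$, followed by the inclusion of $T_\lambda^\vee=\bigotimes_{b\in J_0}\Sym^m(Y_b)$ into $E$.

\subsection{Idempotents at the generic point}

We show that both halves of an idempotent cofiber sequence are detected by $\bar E$. For the algebra we use invariance under infinitesimal translations.

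\begin{lem}\label{lem:taylor}
Let $A$ be an idempotent commutative $E$-algebra. If $A\otimes_E\bar E=0$, then $A=0$.
\end{lem}

\begin{proof}
By \eqref{eq:colim} and compactness of the unit, some $\omega_\lambda$ becomes null in $T_\lambda\otimes A$. Write $\lambda=(J_0,m)$ and set
\[
N=\bigotimes_{b\in J_0}\Sym(Y_b)/\Sym^{>m}(Y_b),\qquad E'=E\otimes N.
\]
Let $\iota\colon E\to E'$ be the inclusion. Let $\tau\colon E\to E'$ be the algebra map given by $y\mapsto y\otimes1+1\otimes y$ on $Y_b$ for $b\in J_0$, and by the inclusion on all other tensor factors. Both are sections of the augmentation $E'\to E$.

Base change along $E'\to E$ is conservative. Indeed, the powers of the augmentation ideal of $N$ give any $E'$-module $M$ a finite filtration with quotients $(M\otimes_{E'}E)\otimes N_j$, where $N_j$ is the part of $N$ of total degree $j$. By Proposition~\ref{prop:standard}(1), the idempotent $E'$-algebras $\iota^*A$ and $\tau^*A$ are equivalent.

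The map $\tau(\omega_\lambda)$ becomes null over $\tau^*A$, and hence over $\iota^*A=A\otimes N$. Now
\[
\tau(\omega_\lambda)=\prod_{b\in J_0}(\omega_b\otimes1+1\otimes\omega_b)^m.
\]
Project to the top degree part $T_\lambda^\vee$ of $N$. We find that the tensor product of the coevaluation of $T_\lambda$ with the unit of $A$,
\[
\one\longrightarrow T_\lambda\otimes T_\lambda^\vee\otimes A,
\]
is null. Composing with the evaluation shows that the unit of $A$ is killed by
\[
\dim T_\lambda=\binom{t+m-1}{m}^{|J_0|}.
\]
This scalar is nonzero, so $A=0$.
\end{proof}

For the coidempotent we use that the origin has infinite depth. A similar phenomenon occurs for equivariant modules over $\Sym(\mathbb C^\infty)$ \cite{SS16}.

\begin{lem}\label{lem:depth}
If an $E$-module $K$ satisfies $K\otimes_E\bar E=0$, then every map $K\to E$ is null.
\end{lem}

\begin{proof}
Let $\mathcal L$ be the localizing subcategory of modules $M$ whose mapping spectrum into $E$ vanishes.

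First let $b\in J$ and $W\in\cA$. We claim that $W\otimes E/(Y_b)\in\mathcal L$. The module $E/(Y_b)$ has the Koszul resolution $\Lambda^\bullet Y_b\otimes E$. So the mapping spectrum is computed by the complex $\Hom(W,\Lambda^\bullet X_b\otimes E)$, whose differential is multiplication by $\omega_b$. It suffices to show that
\[
\omega_b\colon\Lambda^jX_b\otimes\Sym^iY_b\longrightarrow\Lambda^{j+1}X_b\otimes\Sym^{i+1}Y_b
\]
defines a contractible complex. Let $\delta$ be the contraction in the opposite direction. Then
\begin{equation}\label{eq:euler}
\delta\omega_b+\omega_b\delta=t+i-j\qquad\text{on }\Lambda^jX_b\otimes\Sym^iY_b.
\end{equation}
For a vector space of dimension $t$, this is the usual calculation with $\omega_b=\sum_rx_r\otimes y_r$ and $\delta=\sum_r\partial_{x_r}\otimes\partial_{y_r}$. Both sides are linear combinations of walled Brauer diagrams with coefficients polynomial in $t$. These diagrams act independently for large integers $t$, so \eqref{eq:euler} holds for all $t$. Since $t\notin\mathbb Z$, its right side is invertible. This proves the claim. It follows that $\mathcal L$ contains every $E/(Y_b)$-module.

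Next let $M\ne0$ be a discrete module with $M\otimes_E\bar E=0$. Choose a nonzero map $W\to M$ with $W\in\cA$. By \eqref{eq:colim} it is killed by some $\omega_\lambda$. By duality, the submodule it generates is annihilated by the ideal $\prod_{b\in J_0}(Y_b)^m$. Multiplying by the factors $(Y_b)$ one at a time, we find a nonzero submodule annihilated by a single $(Y_b)$. The same applies to every nonzero quotient of $M$. Hence $M$ has a continuous well-ordered filtration with quotients in $\mathcal L$, and $M\in\mathcal L$.

By flatness of $\bar E$, all homotopy objects of $K$ therefore lie in $\mathcal L$. So does $\tau_{\le0}K$, which is the colimit of its bounded truncations. Since $E$ is discrete, every map $K\to E$ factors through $\tau_{\le0}K$, and is null.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
Let $K\to E\to A$ be an idempotent cofiber sequence. Since $K\otimes_EA=0$, Lemma~\ref{lem:generic} shows that $A\otimes_E\bar E=0$ or $K\otimes_E\bar E=0$. In the first case $A=0$ by Lemma~\ref{lem:taylor}. In the second case $K\to E$ is null by Lemma~\ref{lem:depth}, so the equivalence $K\otimes_EK\to K$ is null and $K=0$. Finally, $E\ne0$.
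\end{proof}

\begin{rem}
For an ordinary affine space of dimension $t$, the right side of \eqref{eq:euler} vanishes at $(i,j)=(0,t)$. This is the source of local cohomology at the origin, which is a nontrivial coidempotent.
\end{rem}

\section{Realization of Profinite Graphs}\label{sec:graphs}

We now glue the smashing fields of Section~\ref{sec:field} and compute all smashing ideals of the result. Presenting compact spaces by profinite sets with closed relations is a familiar device; compare \cite{BBSV17}.

\subsection{The algebra of a graph}

\begin{de}
A \textbf{profinite graph} is a pair of continuous maps $d_0,d_1\colon R\to S$ of profinite sets. We write $\Inv(S,R)$ for the frame of open sets $U\subset S$ with $d_0^{-1}U=d_1^{-1}U$.
\end{de}

Let $Z$ be a profinite set with a family of types $(c_z)_{z\in Z}$ such that $z\mapsto c_z(b)$ is locally constant for each $b\in I$. Define the discrete algebra
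\[
\Gamma(Z,c)=\colim_{I_0\subset I\text{ finite}}\ \bigoplus_{\gamma\colon I_0\to\{0,1,*\}}C(Z_\gamma,k)\otimes\bigotimes_{b\in I_0}E_b^{\gamma(b)}.
\]
Here $Z_\gamma$ is the clopen set on which $c_z|_{I_0}=\gamma$, and $C(-,k)$ denotes locally constant functions. This is a $C(Z,k)$-algebra.

The \textbf{stalk} of a $\Gamma(Z,c)$-module $M$ at $z$ is $M_z=\colim_Ne_NM$, where $e_N$ runs through the characteristic functions of the clopen neighbourhoods of $z$. The stalk of $\Gamma(Z,c)$ is $E_{c_z}$, and $M_z$ is the base change of $M$ to it.

\begin{lem}\label{lem:stalk}
A $\Gamma(Z,c)$-module $M$ vanishes if all its stalks vanish. If $M$ is compact or is a commutative algebra, then $\{z\mid M_z=0\}$ is open.
\end{lem}

\begin{proof}
For $W\in\cA$, the group $\Hom(W,\pi_iM)$ is a $C(Z,k)$-module with stalks $\Hom(W,\pi_iM_z)$. This gives the first claim. If $M_z=0$, then by compactness the identity of $M$, respectively its unit, becomes null in some $e_NM$. Then $e_NM=0$.
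\end{proof}

\begin{cons}\label{cons:B}
Let $(S,R)$ be a profinite graph, and take $I$ to be the set of clopen subsets of $S$. For $s\in S$ and $r\in R$, define types by
\[
c_s(b)=\begin{cases}1&s\in b,\\0&s\notin b,\end{cases}
\qquad
c_r(b)=\begin{cases}1&d_0r,\,d_1r\in b,\\0&d_0r,\,d_1r\notin b,\\ *&\text{otherwise.}\end{cases}
\]
Write $E_z=E_{c_z}$ for $z\in S\sqcup R$. Put
\[
P=\Gamma(S,c),\qquad Q=\Gamma(R,c),\qquad P_i=\Gamma(R,c\circ d_i)\quad(i=0,1).
\]
Pullback along $d_i$ gives a map $P\to P_i$. The maps $E_b^*\to E_b^0$ and $E_b^*\to E_b^1$ give a map $Q\to P_i$, whose stalk at $r$ is a map $E_r\to E_{d_ir}$. Define
\[
B=P\times_{P_0\times P_1}Q,
\]
where the pullback is taken in commutative algebras in $\cK$.
\end{cons}

The algebra $B$ need not be discrete. Each $E_z$ is a $B$-algebra, and each $E_r\to E_{d_ir}$ is a map of $B$-algebras. For a $B$-module $M$, write $M_z=M\otimes_BE_z$. Tensoring the defining pullback with $M$ and applying Lemma~\ref{lem:stalk} gives
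\begin{equation}\label{eq:conservative}
M=0\quad\Longleftrightarrow\quad M_z=0\text{ for all }z\in S\sqcup R.
\end{equation}

For $b\in I$, the tautological vectors define compatible maps from $\one$ to $X_b\otimes P$, $X_b\otimes Q$ and $X_b\otimes P_i$. The relevant mapping spaces are discrete, so we obtain a map of $B$-modules
\[
g_b\colon B\longrightarrow X_b\otimes B.
\]
Its stalk at $z$ is zero if $c_z(b)=0$, and is a split monomorphism if $c_z(b)=1$.

\subsection{The smashing frame}

\begin{thm}\label{thm:graph}
For $a\in\cidem(\Mod_B)$, put $U_a=\{s\in S\mid(A_a)_s=0\}$. Then $a\mapsto U_a$ is an isomorphism
\[
\cidem(\Mod_B)\xrightarrow{\ \sim\ }\Inv(S,R).
\]
Moreover, $\cidem_f(\Mod_B)=\mathrm Z(\cidem(\Mod_B))$.
\end{thm}

\begin{proof}
\emph{Step 1: the map is an order embedding.} The set $U_a$ is open by Lemma~\ref{lem:stalk}. By Theorem~\ref{thm:field}, each stalk $(A_a)_z$ is either $0$ or $E_z$. Base change along $E_r\to E_{d_ir}$ therefore shows that
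\[
d_0r\in U_a\iff(A_a)_r=0\iff d_1r\in U_a.
\]
So $U_a$ is invariant, and it determines all stalks of $K_a$ and $A_a$. By \eqref{eq:conservative}, we have $K_a\otimes_BA_{a'}=0$ if and only if $U_a\subset U_{a'}$.

\emph{Step 2: a candidate for each invariant open set.} Let $U\in\Inv(S,R)$, and put $\tilde U=U\sqcup d_0^{-1}U\subset S\sqcup R$. We use two properties of $\tilde U$:
\begin{itemize}
\item if $z\in\tilde U$, then $c_z(b)=1$ for some clopen $b\subset U$;
\item if $z\notin\tilde U$, then $c_z(b)=0$ for every clopen $b\subset U$.
\end{itemize}
Both hold because an edge has either both ends or neither end in $U$.

The complement of $\tilde U$ is a profinite graph. Restrict the families of types to it, keeping the same index set $I$. This gives quotients of $P$, $Q$ and $P_i$. Let $A$ be their pullback, and let $K$ be the fiber of the algebra map $B\to A$.

\emph{Step 3: $A_z=0$ for $z\in\tilde U$.} Choose a clopen $b\subset U$ with $c_z(b)=1$. The image of $g_b$ in $X_b\otimes A$ is null. Indeed, $\Map(\one,X_b\otimes A)$ is a pullback of discrete spaces, and $g_b$ vanishes in each of them. On the other hand, $g_b$ is a split monomorphism over $E_z$. Over $A\otimes_BE_z$ it is both null and a split monomorphism, so this algebra is zero.

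\emph{Step 4: $K_z=0$ for $z\notin\tilde U$.} Let $\eta_b\colon B\to N_b$ be the cofiber of the dual map $g_b^\vee\colon Y_b\otimes B\to B$. The stalk of $\eta_b$ at $z$ is null if $c_z(b)=1$, and is a split monomorphism if $c_z(b)=0$. Form the infinite tensor product over $B$
\[
N=\bigotimes_{b\subset U\text{ clopen}}\ \bigotimes_{n\in\mathbb N}N_b,
\]
that is, the filtered colimit of the finite tensor products along the maps $\eta_b$.

If $z\in\tilde U$, then every term of this system admits a transition map with null stalk at $z$. So $N_z=0$. The module $K$ is the pullback of the kernels of the quotient maps from Step 2. These kernels are modules over $P$, $Q$ and $P_i$, whose stalks vanish outside $\tilde U$. By Lemma~\ref{lem:stalk}, their tensor products with $N$ over $B$ vanish. Hence $K\otimes_BN=0$.

If $z\notin\tilde U$, then all transition maps have split monomorphic stalks at $z$. So a nonzero map from a compact object to $K_z$ remains nonzero in $K_z\otimes_BN=0$. Therefore $K_z=0$.

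\emph{Step 5: surjectivity.} At each $z$, either $K_z$ or $A_z$ vanishes. By \eqref{eq:conservative}, we get $K\otimes_BA=0$. Thus $K\to B$ is coidempotent, and the associated open set is $U$.

\emph{Step 6: the atomic ideals.} Let $M$ be a compact $B$-module and let $a=\langle M\rangle$. The base change of $a$ to $E_s$ is the ideal $\langle M_s\rangle$ in a smashing field. Hence $U_a=\{s\mid M_s\ne0\}$. This set is closed by Lemma~\ref{lem:stalk}. Its complement is an invariant open set, so $a$ is complemented. Now apply Proposition~\ref{prop:standard}(4).
\end{proof}

\subsection{Closed relations and stably compact spaces}

A directed edge can be replaced by an infinite chain of undirected edges converging to its source.

\begin{thm}\label{thm:relation}
For every closed relation $R$ on a profinite set $S$, there is a compactly-rigidly generated $\cC$ with $\cidem(\cC)\simeq\cO(S,R)$ and $\cidem_f(\cC)=\mathrm Z(\cidem(\cC))$.
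\end{thm}

\begin{proof}
By Theorem~\ref{thm:graph}, it suffices to find a profinite graph with $\Inv(S',R')\simeq\cO(S,R)$. Write $r=(r^-,r^+)$ for $r\in R$. Let
\[
S'=S\sqcup(R\times\mathbb N)=\varprojlim_n\bigl(S\sqcup(R\times\{0,\dots,n\})\bigr),
\]
where the transition map sends $(r,n+1)$ to $r^-$. Thus $(r,n)$ converges to $r^-$, and $(r,n)\mapsto r^-$ extends to a continuous retraction $\pi\colon S'\to S$.

Let $R'=\bigl(R\times(\mathbb N\cup\{\infty\})\bigr)\sqcup R$. The edge $(r,n)$ joins $(r,n)$ to $(r,n+1)$. The edge $(r,\infty)$ is a loop at $r^-$. The edge $r$ joins $(r,0)$ to $r^+$. The two endpoint maps are continuous.

An invariant subset $U'\subset S'$ is determined by $U=U'\cap S$, since $(r,n)\in U'$ if and only if $r^+\in U$. If $U'$ is open and $r^-\in U$, then $(r,n)\in U'$ for large $n$, so $r^+\in U$. Hence $U\in\cO(S,R)$. Conversely, for $U\in\cO(S,R)$ the corresponding invariant set is the union of $\pi^{-1}U$ and the open sets $\{r\mid r^+\in U\}\times\{n\}$. So it is open.
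\end{proof}

\begin{cor}\label{cor:stably}
For every stably compact space $X$ there is a compactly-rigidly generated $\cC$ with $\cidem(\cC)\simeq\cO(X)$, whose Balmer spectrum is the Stone space of the Boolean algebra of clopen subsets of $X$.
\end{cor}

\begin{proof}
Choose a continuous surjection $q$ from a profinite set $S$ onto $X$ with its patch topology. It is a quotient map. The relation $R=\{(s,s')\mid q(s)\le q(s')\}$ is closed. The elements of $\cO(S,R)$ are the preimages of the patch-open upper sets, that is, of the open sets of $X$. Apply Theorem~\ref{thm:relation}. Since $X$ is compact, $\mathrm Z(\cO(X))$ is the frame of ideals of its Boolean algebra of clopen sets.
\end{proof}

\begin{rem}
Let $X$ be a continuum with more than one point. Two distinct points give nonzero idempotent algebras in $\cC$ with zero tensor product. Their homological supports are nonempty and disjoint \cite{Bal20}, although the Balmer spectrum is a point. Any such $\cC$ thus violates the nerves of steel conjecture, which explains the role of the example of \cite{BHR26}.
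\end{rem}

\section{Locally Compact Spaces and Closed Relations}\label{sec:topology}

It remains to pass from stably compact spaces to all spaces in Theorem~\ref{thmA}. We prove the following.

\begin{thm}\label{thm:presentation}
Let $X$ be a second countable, locally compact sober space with connected limits. Then $\cO(X)\simeq\cO(S,R)$ for a closed relation $R$ on a profinite set $S$.
\end{thm}

We first present $X$ by countably many profinite sets and relations. We then use connected limits to compactify the presentation. Fix such an $X$, which we may assume to be nonempty.

\subsection{Towers}

Fix a countable basis of $X$ that contains $\emptyset$ and is closed under finite unions. Enumerate the pairs of basic open sets as $(B_j,B_j')_{j\ge0}$.

An open set $O$ is \textbf{$n$-small} in an open set $W$ if $O\ll W$ and, for each $j\le n$ with $W\subset B_j\cup B_j'$, we have $O\subset B_j$ or $O\subset B_j'$. Open subsets of $n$-small sets are $n$-small. By local compactness, every point of $W$ has an $n$-small neighbourhood.

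\begin{de}
A \textbf{tower} $V$ consists of finite sets $V_n$ of vertices, parent maps $V_{n+1}\to V_n$, and nonempty open sets $W(v)\subset X$, called labels. We require that $V_0$ is a single root with label $X$, and that the label of each $v\in V_{n+1}$ is $n$-small in the label of its parent.

The parent maps need not be surjective. We write $|V|=\varprojlim_nV_n$ for the profinite set of \textbf{branches} $\sigma=(\sigma_n)$. The \textbf{cylinder} of a vertex is the set of branches through it.
\end{de}

\begin{lem}\label{lem:branch}
For each branch $\sigma$ there is a unique point $p(\sigma)\in X$ with neighbourhood basis $\{W(\sigma_n)\}_n$. The map $p\colon|V|\to X$ is continuous.
\end{lem}

\begin{proof}
The open sets containing some $W(\sigma_n)$ form a proper filter. Since $W(\sigma_{n+1})\ll W(\sigma_n)$, a directed union in this filter has a member in the filter.

Suppose that $O\cup O'$ is in the filter. Then so is $B_j\cup B_j'$ for some $j$ with $B_j\subset O$ and $B_j'\subset O'$. For large $n$, the set $W(\sigma_{n+1})$ lies in $B_j$ or in $B_j'$. So the filter is completely prime, and sobriety gives $p(\sigma)$. The preimage of an open set $O$ is the union of the cylinders whose labels lie in $O$.
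\end{proof}

\begin{lem}\label{lem:graft}
Let $v\in V_n$ and $O\ll O'\subset W(v)$. One can enlarge $V$ to a tower $V'$ by adjoining descendants of $v$, with labels contained in $O'$, so that the following holds. For each continuous map $x\colon N\to O$ from a profinite set, there is a continuous map $s\colon N\to|V'|$, with values in the new branches, such that $p(s(\nu))\le x(\nu)$ for all $\nu$.
\end{lem}

We call this \textbf{grafting} $(O,O')$ at $v$, and we call $s$ a \textbf{lift} of $x$.

\begin{proof}
Each point of $O'$ has open neighbourhoods $H\ll W\subset O'$ with $W$ being $n$-small in $W(v)$. Finitely many of the sets $H$ cover $O$. For each of them adjoin a child $u$ of $v$ with label $W(u)=W$, and record $H(u)=H$. Repeat at $u$ with $(H(u),W(u))$ in place of $(O,O')$, and continue. The sets $H(u')$ for the children $u'$ of a new vertex $u$ then cover $H(u)$.

Open covers of a profinite set have finite clopen refinements. We can therefore choose inductively, for $m>n$, locally constant maps $u_m$ from $N$ to the new vertices of level $m$, such that $x(\nu)\in H(u_m(\nu))$ and $u_{m+1}(\nu)$ is a child of $u_m(\nu)$. These define $s$. Every neighbourhood of $p(s(\nu))$ contains some $W(u_m(\nu))$, and hence contains $x(\nu)$.
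\end{proof}

\begin{prop}\label{prop:sigma}
Every tower $V^0$ extends to a sequence of towers $V^0\subset V^1\subset\cdots$ with the following property. Write $D_m=|V^m|$. There are closed subsets $N_m\subset D_m$ and continuous maps $s_m\colon N_m\to D_m$ with $p(s_m(\tau))\le p(\tau)$, such that taking preimages under $p$ identifies $\cO(X)$ with the poset of sequences of open sets $U_m\subset D_m$ satisfying
\[
U_{m+1}\cap D_m=U_m,\qquad s_m^{-1}(U_m)\subset U_m.
\]
\end{prop}

\begin{proof}
Enumerate the pairs of basic open sets $O\ll O'$ as $(O_m,O_m')_{m\ge0}$. For a vertex $v$ of $V^m$, let $O_m(v)$ be the union of the labels of its children in $V^m$. Then $O_m(v)\ll W(v)$. Obtain $V^{m+1}$ from $V^m$ by grafting $(O_m,O_m')$ at the root and $(O_m(v),W(v))$ at every vertex $v$ of $V^m$. Each level remains finite, since a graft only adds vertices of strictly higher level.

For each $m$, each vertex $v$ of $V^m$, each $i$, and each cylinder $N\subset D_i$ with $p(N)\subset O_m(v)$, choose a lift $N\to D_{m+1}$ of $p|_N$ into the graft at $v$. There are countably many such choices. Give them distinct indices $l\ge\max(i,m+1)$, and regard them as maps $s_l\colon N_l\to D_l$. Put $N_l=\emptyset$ for the unused indices.

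The preimages of an open set of $X$ satisfy the stated conditions. Conversely, let $(U_m)$ satisfy them, and let $\sigma\in U_m$. For some $n$, the open set $U_{m+1}$ contains the cylinder of $\sigma_n$ in $D_{m+1}$. So it contains the graft at $\sigma_n$. Every $\tau\in D_i$ with $p(\tau)\in O_m(\sigma_n)$ lies in the domain of a chosen lift into that graft. Hence $\tau\in U_i$. Since
\[
p(\sigma)\in W(\sigma_{n+1})\subset O_m(\sigma_n),
\]
the sequence $(U_m)$ is the preimage of the union of the open sets $O_m(\sigma_n)$ obtained in this way.

Finally, taking preimages reflects inclusions. Let $G,G'$ be open and $x\in G\setminus G'$. Choose $m$ with $x\in O_m\ll O_m'\subset G$. A lift of $x$ into the graft of $(O_m,O_m')$ is a branch $\sigma$ with $p(\sigma)\in G$ and $p(\sigma)\le x$. Thus $p(\sigma)\notin G'$.
\end{proof}

\subsection{Connected towers}

The hypothesis on ultrafilters enters in the choice of $V^0$.

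\begin{de}
A tower is \textbf{connected} if each $V_n$ carries a reflexive symmetric relation $\sim$ such that:
\begin{enumerate}
\item if $v\sim w$ in $V_{n+1}$, with parents $\bar v$ and $\bar w$, then $\bar v\sim\bar w$ and $W(v)\subset W(\bar w)$;
\item for every $x\in X$, the set $V_n(x)=\{v\in V_n\mid x\in W(v)\}$ is nonempty and connected under $\sim$.
\end{enumerate}
\end{de}

By (1), two branches with $\sigma_n\sim\sigma_n'$ for all $n$ satisfy $p(\sigma)=p(\sigma')$.

\begin{prop}\label{prop:connected}
There is a connected tower.
\end{prop}

\begin{proof}
Suppose that $V_n$ has been constructed. Its labels cover the compact space $X$. So there is a finite cover of $X$ by nonempty open sets $O_i$, each $n$-small in the label of some $v_i\in V_n$.

A \emph{chain} from $i$ to $j$ is a path $v_i=w_0\sim\cdots\sim w_r=v_j$ in $V_n$, together with open sets $L_l$ that are $n$-small in $W(w_l)$. Its \emph{trace} is
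\[
L=O_i\cap O_j\cap L_0\cap\cdots\cap L_r.
\]
We claim that finitely many traces cover $O_i\cap O_j$.

If not, some ultrafilter $\fU$ contains $O_i\cap O_j$ and contains no trace. Let $\Lambda$ be its set of limits. Since $O_i\ll W(v_i)$ and $O_j\ll W(v_j)$, the set $\Lambda$ meets $W(v_i)$ and $W(v_j)$.

Consider the graph $V_n(\Lambda)=\bigcup_{y\in\Lambda}V_n(y)$. Each $V_n(y)$ lies in one component of it. This component depends locally constantly on $y$, because labels are open. Since $\Lambda$ is connected, so is $V_n(\Lambda)$.

Choose a path $(w_l)$ from $v_i$ to $v_j$ in $V_n(\Lambda)$. Choose each $L_l$ to be an $n$-small neighbourhood of a point of $\Lambda\cap W(w_l)$. Then each $L_l$ belongs to $\fU$, and so does the trace. This contradiction proves the claim.

For each pair $i\ne j$, fix finitely many chains whose traces are nonempty and cover $O_i\cap O_j$. Let $V_{n+1}$ have the following vertices:
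\begin{itemize}
\item each index $i$, with parent $v_i$ and label $O_i$;
\item for each chosen chain $\gamma$ and $0\le l\le r$, a vertex $(\gamma,l)$, with parent $w_l$ and with the trace of $\gamma$ as label.
\end{itemize}
Let $\sim$ be the reflexive symmetric relation generated by
\[
i\sim(\gamma,0)\sim\cdots\sim(\gamma,r)\sim j.
\]
All labels are $n$-small in the labels of their parents, and condition (1) holds.

If $V_{n+1}(x)$ contains one vertex of a chain, it contains the whole chain and both ends. If it contains $i$ and $j$, it contains a chain between them. It contains at least one $i$. This proves (2).
\end{proof}

\subsection{Compactification}

We place the sets $D_m$ further and further out along a connected tower. Each relation between them is subdivided into short steps, so that the relations accumulate only at pairs of branches over the same point.

\begin{proof}[Proof of Theorem~\ref{thm:presentation}]
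Apply Proposition~\ref{prop:sigma} to a connected tower $V=V^0$. From now on we regard the sets $D_m$ as disjoint.

By a \emph{link} we mean a profinite set $N$ with continuous maps $\alpha,\beta\colon N\to\bigsqcup_mD_m$ such that $p\alpha\le p\beta$. At stage $m$ we have three links. Two are given by the identity of $D_m$ and the inclusion $D_m\to D_{m+1}$, taken in either order. The third has $\alpha=s_m$, and $\beta$ is the inclusion $N_m\to D_m$. Proposition~\ref{prop:sigma} identifies $\cO(X)$ with the open sets $U\subset\bigsqcup_mD_m$ such that $\alpha^{-1}U\subset\beta^{-1}U$ for every link.

\emph{The pieces.} A \emph{piece} will be a profinite set located at a vertex $v$ of $V$, together with a continuous map to $W(v)$.

For each $m\ge0$, choose a locally constant map $\ell\colon D_m\to V_m$ with $p(\tau)\in W(\ell(\tau))$. This is possible because the labels on level $m$ cover $X$. For $m\ge1$, the fibers of $\ell$ make $D_m$ into finitely many pieces.

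Let $(N,\alpha,\beta)$ be a link of stage $m$, and let $\nu\in N$. Let $v$ and $w$ be the ancestors in $V_m$ of $\ell(\alpha\nu)$ and $\ell(\beta\nu)$; a vertex counts as its own ancestor here. Since $p\alpha\nu\le p\beta\nu$, both lie in $V_m(p\beta\nu)$. So they are joined by a path
\[
v=v_0\sim\cdots\sim v_r=w
\]
in $V_m(p\beta\nu)$. The same path works for all nearby $\nu$. Partition $N$ into finitely many clopen sets $N'$, each with a single such path. For each $N'$ and each $0\le j\le r$, add a copy $\{\nu_j\mid\nu\in N'\}$ of $N'$ as a piece located at $v_j$, mapping to $X$ by $p\beta$.

\emph{The profinite set.} Only finitely many pieces are located on each level. Define
\[
S=\varprojlim_n\bigl(V_n\sqcup\{\text{points of pieces on levels}\le n\}\bigr).
\]
The transition map sends a vertex of $V_{n+1}$, and every piece located there, to the parent of that vertex. Then $S$ is a metrizable profinite set. It is the disjoint union of $D_0=|V|$ and the pieces, and each piece is open.

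The given maps to $X$ assemble to $q\colon S\to X$. This map is continuous at a branch $\sigma$, because the preimage in $S$ of the vertex $\sigma_n$ is mapped into $W(\sigma_n)$.

\emph{The relation.} For each $N'$ and $\nu\in N'$, put into $R$ the pair $(\alpha\nu,\nu_0)$. Also put in the pairs $(\nu_j,\nu_{j+1})$ and $(\nu_r,\beta\nu)$, in both orders. Finally add the closed set
\[
R_\infty=\{(\sigma,\sigma')\in D_0\times D_0\mid\sigma_n\sim\sigma_n'\text{ for all }n\}.
\]
The pairs of any fixed stage form a compact set. For a pair of stage $m>n$, both points project to vertices in $V_n$, and these vertices are related by $\sim$. Hence a convergent sequence of pairs whose stages tend to infinity has its limit in $R_\infty$. It follows that $R$ is closed.

\emph{The open sets.} Every $(s,s')\in R$ satisfies $q(s)\le q(s')$. So $q^{-1}$ maps $\cO(X)$ into $\cO(S,R)$, and it reflects inclusions by Proposition~\ref{prop:sigma}.

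Let $U\in\cO(S,R)$. Its restriction to $\bigsqcup_mD_m$ is open and satisfies the condition for every link. So this restriction is the preimage of an open set $O\subset X$. Moreover, $\nu_j\in U$ if and only if $\beta\nu\in U$, that is, if and only if $q(\nu_j)\in O$. Therefore $U=q^{-1}O$.
\end{proof}

\subsection{The classification}

\begin{thm}\label{thm:main}
The three conditions of Theorem~\ref{thmA} are equivalent. When they hold, $\cC$ can be chosen with $\cidem_f(\cC)=\mathrm Z(\cidem(\cC))$.
\end{thm}

\begin{proof}
Assume (1). By Theorem~\ref{thm:continuous}, $F$ is the topology of a locally compact sober space. This space has connected limits by Proposition~\ref{prop:limits}, which gives (2). A space as in (2) is second countable, so (2) implies (3) by Theorem~\ref{thm:presentation}. Theorem~\ref{thm:relation} shows that (3) implies (1) and gives the last assertion.
\end{proof}

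\begin{ex}\label{ex:list}
Let $Y$ be second countable and sober. Then $Y^+$ is sober. Every nonempty closed subset of $Y^+$ contains the added point and is connected, and every ultrafilter converges to that point. So $Y^+$ has connected limits. Thus $\cO(Y^+)$ is a smashing frame if and only if $Y$ is locally compact. This excludes $\mathbb Q^+$ and $(\mathbb N^{\mathbb N})^+$, although their frames are compact, spatial and $\omega_1$-coherent.

The interval $[-1,1]$ with a doubled origin is compact, locally compact, sober and second countable. An ultrafilter approaching the origin from the right has the two origins as its set of limits, and this set is disconnected. So its topology is not a smashing frame. It becomes one after passing to $(-)^+$.
\end{ex}

We end with two problems left open by these results.

\begin{qu}
Is every continuous, $\omega_1$-coherent frame whose space of points has connected limits a smashing frame?
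\end{qu}

\begin{qu}
Is the inductive dimension of $\Idem(\Sp_{T(n)})$ finite at every prime and height? By Corollary~\ref{cor:spectra}, a positive answer would prove that $\Idem(\Sp)$ is spatial.
\end{qu}

\end{document}
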